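\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbf R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\inddiff}{\operatorname{inddiff}}
\newcommand{\dist}{\mathsf d}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Metrics with invertible Dirac operator]{The homotopy type of spaces of metrics with invertible Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a compact connected spin manifold of dimension at least three, with or without boundary, the index difference is a weak homotopy equivalence from the space of metrics with invertible Dirac operator to a real $K$-theory space, and that the index decides whether such metrics exist. The result holds with coefficients in any group $C^*$-algebra. Thus the index theoretic conjectures on existence and classification of metrics of positive scalar curvature become true, for all fundamental groups, when the curvature condition is replaced by its spectral consequence.
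\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the homotopy type of the space of metrics with invertible Dirac operator, and explain what this says about spaces of metrics of positive scalar curvature.

Let $M$ be a compact connected spin manifold of dimension $n$ with collared, possibly empty, boundary. Let $\cR^+(M)$ be the space of metrics of positive scalar curvature which are products near $\partial M$. Chernysh \cite{Che06} proved that the restriction $\cR^+(M)\to\cR^+(\partial M)$ is a quasifibration over its image. This leaves two questions: which metrics $h$ lie in the image, and what is the homotopy type of the fiber $\cR^+(M)_h$? Index theory proposes an answer to each. An index has to vanish for the fiber to be nonempty, and Hitchin's index difference \cite{Hit74} maps the fiber to a $K$-theory space. For closed manifolds and $n\ge5$ the first answer is the Gromov--Lawson--Rosenberg conjecture, which holds in the simply connected case \cite{Sto92} and fails in general \cite{Sch98}. The index difference is highly nontrivial for $n\ge 6$ \cite{BERW17,ERW19}, but whether it is an equivalence is not known even for $S^n$, $n\ge5$.

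These invariants use the curvature only through the Lichnerowicz formula, which makes the Dirac operator invertible. We prove that for this weaker condition both answers are correct.

Put $\pi=\pi_1(M)$. Let $A$ be a real $C^*$-algebra generated by a unitary representation of $\pi$, for example $\R$, $C^*_r\pi$ or $C^*_{\max}\pi$, and let $\cL=\widetilde M\times_\pi A$. We write $\hat M=M\cup(\partial M\times[0,\infty))$ and extend metrics to $\hat M$ as products. Let $D_g$ be the Clifford linear Dirac operator of $(\hat M,g)$ twisted by $\cL$. We call $g$ \emph{invertible} if $D_g$ has a bounded inverse. Fix a metric $h$ on $\partial M$ whose Dirac operator twisted by $\cL|_{\partial M}$ is invertible, and denote by $\cR^A(M)_h$ the space of invertible metrics equal to $h+dt^2$ near $\partial M$, with the $C^\infty$ topology. If $h$ has positive scalar curvature, then $\cR^+(M)_h\subset\cR^A(M)_h$.

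The operators $D_g$ are Fredholm and have an index $\ind(M,h)\in KO_n(A)$. More generally, a family of metrics over a finite complex $X$ which is invertible over a subcomplex $Y$ has an index in
\[
KO^{-n}(X,Y;A):=KO_n\big(C_0(X\setminus Y;A)\big).
\]
Given $g_0\in\cR^A(M)_h$, the index of the paths $(1-t)g_0+tg$ defines the \emph{index difference}, a map from $\cR^A(M)_h$ to the space $\Omega^{\infty+n+1}KO(A)$, whose $k$-th homotopy group is $KO_{n+k+1}(A)$; see \cite{Ebe17,ERW19}.

\begin{thm}\label{main}
Let $n\ge3$. The space $\cR^A(M)_h$ is nonempty if and only if $\ind(M,h)=0$. In that case
\[
\inddiff\colon\cR^A(M)_h\longrightarrow\Omega^{\infty+n+1}KO(A)
\]
is a weak homotopy equivalence.
\end{thm}

The proof goes through an intermediate space, that of pairs $(g,K)$ with $K$ a compact operator and $D_g+K$ invertible. Comparing this space with $K$-theory is a matter of functional analysis, see Lemma~\ref{ktheory}. The main point is that $K$ can be traded for a change of the metric, see Lemma~\ref{trade}. A thin $1$-handle couples the values of a spinor at its two feet, and a large number of such handles imitates an arbitrary integral operator. The handles are then cancelled by surgeries which the Dirac operator does not notice. The last step needs $n\ge3$, and the theorem is false for $S^2$, where all metrics are invertible.

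The case $A=C^*_r\pi$ is a spectral form of the Gromov--Lawson--Rosenberg conjecture.

\begin{thm}\label{cover}
A closed connected spin manifold $M$ of dimension $n\ge3$ has a metric for which zero is not in the spectrum of the Dirac operator of $\widetilde M$ if and only if its Rosenberg index vanishes in $KO_n(C^*_r\pi)$. Two such metrics, in particular two metrics of positive scalar curvature, can be joined by a path of such metrics if and only if their index difference vanishes in $KO_{n+1}(C^*_r\pi)$.
\end{thm}

Another consequence of Theorem~\ref{main} concerns fiber bundles. No relation between the dimensions of the base and the fiber is assumed.

\begin{thm}\label{bundle}
Let $E\to X$ be a smooth bundle over a finite complex, with closed connected fibers of dimension $n\ge3$ and a spin structure on the vertical tangent bundle. There is a fiberwise metric without harmonic spinors on any fiber if and only if the family index vanishes in $KO^{-n}(X)$.
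\end{thm}

For closed $M$ and $A=\R$, the existence statement of Theorem~\ref{main} is due to Ammann, Dahl and Humbert \cite{ADH09}, after work of Maier \cite{Mai97} and of B\"ar and Dahl \cite{BD02}. Nontrivial homotopy classes in $\cR^\R(M)$ were found in \cite{Hit74,Bar96,Dah08,CSS18,BERW17}, and for surfaces by Lockman \cite{Loc26}. Gro\ss e and Pederzani \cite{GP22} proved that its homotopy type is a cobordism invariant, and Ammann and Dahl \cite{AD25} that it is connected in dimensions $2$ and $4$. Dahl and Gro\ss e \cite{DG14} studied manifolds with boundary and concordance.

Our tools also have precedents. The use of handles to perturb harmonic spinors, and of the spectral gap of a sphere to control surgery, comes from \cite{ADH09}; Lemma~\ref{axial} is a rotationally symmetric version of the surgery argument given there. For the Laplacian it is known from homogenization theory that many small handles produce a nonlocal term \cite{BMK97}. Lemma~\ref{ktheory} is a real and relative version of the existence of trivializing perturbations \cite{MP97,LP03}.

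\begin{rem}
We do not determine the homotopy type of $\cR^+(M)_h$. Theorem~\ref{main} identifies the index difference on this space with the inclusion $\cR^+(M)_h\subset\cR^A(M)_h$. So every homotopy invariant of metrics of positive scalar curvature which extends to invertible metrics factors through the index difference. For instance, concordant metrics of positive scalar curvature on a closed manifold have zero index difference in $KO_{n+1}(\R)$ \cite{Ebe17}, and hence are isotopic through metrics without harmonic spinors.
\end{rem}

\begin{exmp}
Let $M$ be closed, with $n\ge3$ and zero index in $KO_n(\R)$. The space of metrics without harmonic spinors is connected for $n\equiv2,4,5,6\pmod 8$, has two components for $n\equiv0,1\pmod 8$, and has infinitely many for $n\equiv3,7\pmod 8$. It is never contractible. Thus every closed spin manifold of dimension at least three carries a metric with harmonic spinors. For $S^3$ the space is weakly equivalent to $\mathbf Z\times BSp$, whereas $\cR^+(S^3)$ is contractible \cite{BK19}. For $S^4$ it is connected, whereas $\cR^+(S^4)$ is not \cite{KPT26}.
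\end{exmp}

\section{Proofs of Theorems}

From now on $n\ge 3$, and a metric means a metric on $\hat M$ equal to $h+dt^2$ outside a compact set. A family is a continuous family over a finite complex, with this compact set fixed. Pulling back by a diffeotopy which translates the end shows that this convention does not change the weak homotopy type of the space of invertible metrics.

Let $\Cl_n$ be the real Clifford algebra, with $e_i^2=-1$ and $e_i^*=-e_i$, and let $\cB=\Cl_n\otimes A$. The $L^2$ sections of $(P_{\Spin}\times_{\Spin(n)}\Cl_n)\otimes\cL$ form a graded Hilbert $\cB$-module $H$. We identify these modules for different metrics by the pointwise isomorphism of \cite{BG92} and the square root of the ratio of the volume forms. The following facts are standard, see \cite{Bun95,Ebe16}. The operator $D_g$ is odd, self-adjoint and regular, and its domain is the Sobolev module $H^1$. Multiplication by a bounded function of compact support is a compact operator $H^1\to H$. The operator $b(D_g)$ is compact if $b$ is continuous and supported sufficiently near $0$. Conformal covariance takes the form
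\begin{equation}\label{conf}
D_{\lambda^2g}=\lambda^{-1/2}D_g\lambda^{-1/2}.
\end{equation}
The local formula for $D_g$ and the Sobolev inequality give
\begin{equation}\label{cont}
\|D_g-D_{g'}\|_{H^1\to H}\le C\big(\|g-g'\|_{C^0}+\|\nabla(g-g')\|_{L^n}\big)
\end{equation}
for uniformly equivalent metrics in a $C^1$-bounded set.

A \emph{pair} $(g,K)$ consists of a metric and an odd self-adjoint compact operator on $H$. It is \emph{invertible} if $D_g+K$ is; this is an open condition. The index is defined for families of pairs just as for metrics. We say that $K$ is supported in $U$ if $K=1_UK1_U$. By \eqref{conf}, invertibility is not affected by a conformal change which is trivial on such a set $U$.

If $\cV$ is a Hilbert space representation of $A$, then $H\otimes_A\cV$ is the Hilbert space of spinors with values in a flat bundle with fiber $\cV$. Operator bounds on $H$ imply the same bounds on $H\otimes_A\cV$, and conversely if $\cV$ is faithful. A \emph{zero mode} of $(g,K)$ is an element of the kernel of $D_g+K$ on $H\otimes_A\cV$, for some $\cV$.

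\begin{lem}\label{kernel}
A pair is invertible if and only if all its zero modes vanish.
\end{lem}

\begin{proof}
Suppose that $0$ is in the spectrum of $T=D_g+K$. Choose $b\colon\R\to[0,1]$, supported near $0$, with $b^{-1}(1)=\{0\}$. Then $b(T)$ is a positive compact operator of norm $1$ on the Hilbert $A$-module $H$. After complexifying, some state of the algebra of compact operators takes the value $1$ on $b(T)$, and the corresponding cyclic vector is fixed by $b(T)$. By Morita equivalence every nondegenerate representation of this algebra has the form $H\otimes_A\cV$. The cyclic vector is therefore a nonzero zero mode. The converse is clear.
\end{proof}

\begin{lem}\label{weak}
Let $T=D_g+K$ be invertible. Let $S_m$ be uniformly bounded self-adjoint operators on $H$, supported in a fixed compact set $\Omega$, such that $\langle\phi',S_m\phi\rangle\to0$ in $\cB$ for all smooth compactly supported $\phi,\phi'$. Then $T+S_m$ is invertible for large $m$, and the inverses are uniformly bounded as operators $H\to H^1$.
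\end{lem}

\begin{proof}
The operator $1_\Omega T^{-1}$ is compact, so it is a norm limit of finite sums of operators $\phi\langle\phi',\cdot\rangle$. Hence $\|T^{-1}S_mT^{-1}\|\to0$. The operators $Z_m=S_mT^{-1}$ are bounded and satisfy $\|Z_m^2\|\to0$. Now use $(T+S_m)^{-1}=T^{-1}(1-Z_m)(1-Z_m^2)^{-1}$.
\end{proof}

The same proof works uniformly in families, and also after a finitely generated summand is added to $H$.

We call a spin $n$-manifold with a flat bundle \emph{axial} if it carries an action of $O(n-1)$ with the following properties. Near a fixed point the action is the standard one on $\R\times\R^{n-1}$. The complement of the fixed set is equivariantly diffeomorphic to $\Sigma\times S^{n-2}$ for a surface $\Sigma$. On this complement the flat bundle is pulled back from $\Sigma$, and the spin structure is a product in which $S^{n-2}$ has its bounding spin structure.

An invariant metric on an axial manifold has the form $g_\Sigma+f^2g_{S^{n-2}}$, where $f$ is the radius of the orbits. It is conformal to the product $f^{-2}g_\Sigma+g_{S^{n-2}}$. On this product $D^2=D_\Sigma^2+D_{S^{n-2}}^2\ge(n-2)^2/4$. By conformal covariance,
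\begin{equation}\label{hardy}
\frac{(n-2)^2}4\int f^{-1}|\phi|^2\le\int f\,|D\phi|^2
\end{equation}
for smooth compactly supported spinors $\phi$ vanishing near the fixed set. The vanishing condition can be dropped, because cutting off at $f\sim a$ changes the right side by $O(a^{n-2})$.

In the next lemma $Z$ is any spin manifold with a flat bundle of the kind considered above. The axial subset and the curves may vary continuously with $x$.

\begin{lem}\label{axial}
Let $(g_x,K_x)$ be a family of invertible pairs on $Z$. Let $N\subset Z$ be an open axial subset on which $g_x$ is invariant, and suppose that $K_x$ is supported outside $N$. Let $\Gamma$ be a finite disjoint union of compact arcs and circles in the fixed set of $N$. Then there is $r>0$ with the following property. Suppose that $(Z',g')$ is obtained from $(Z,g_x)$ by replacing the $r$-neighborhood of $\Gamma$ by any compact piece, in such a way that $N$ becomes an axial manifold $N'$ with an invariant metric. Then $(g',K_x)$ is invertible.
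\end{lem}

\begin{proof}
Let $\dist$ be the distance from $\Gamma$ in $Z$. Fix $r_0$ such that $\{\dist\le 2r_0\}$ is a compact subset of $N$, and let $r<r_0$. The constants below do not depend on $x$, $r$, $Z'$ or $\cV$. Let $\psi$ be a zero mode on $Z'$, and put $\mu=\int_{\dist\ge r_0}|\psi|^2$. Let $U'\subset N'$ be the complement of $\{\dist\ge r_0\}$ in $Z'$. On $N'$ we have $D\psi=0$. Applying \eqref{hardy} to $\psi$ times a fixed cutoff function, which passes from $1$ to $0$ as $\dist$ goes from $r_0$ to $2r_0$, gives
\begin{equation}\label{inner}
\int_{U'}f^{-1}|\psi|^2\le C\mu .
\end{equation}

Let $\eta$ be $0$ for $\dist\le r$, be $1$ for $\dist\ge r_0$, and be linear in $\log\dist$ in between. Then $\eta\psi$ is an $H^1$ spinor on $Z$, and $(D_{g_x}+K_x)(\eta\psi)=d\eta\cdot\psi$. As $\Gamma$ has codimension $n-1>n/2$, the function $\dist^{-1}$ is locally in $L^{n/2}$. By the H\"older and Sobolev inequalities, $\int_{\dist<r_0}\dist^{-1}|\phi|^2\le C\|\phi\|^2_{H^1}$ for all $\phi$. We also have $f\le C\dist$ on $\{\dist\le r_0\}$. Using these facts and \eqref{inner}, we get
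\[
\|d\eta\cdot\psi\|^2_{H^{-1}}\le C\int\dist\,|d\eta|^2|\psi|^2
\le\frac{C}{\log^2(r_0/r)}\int_{r<\dist<r_0}f^{-1}|\psi|^2\le\frac{C\mu}{\log^2(r_0/r)} .
\]
The inverse of $D_{g_x}+K_x$ is bounded from $H^{-1}$ to $H$. Therefore
\[
\mu\le\|\eta\psi\|^2\le C\mu/\log^2(r_0/r).
\]
For small $r$ this forces $\mu=0$, and then $\psi=0$ by \eqref{inner}. Now apply Lemma~\ref{kernel}.
\end{proof}

Next we compute the effect of a thin handle. Let $\rho>0$ and $o=6\rho e_1$. Let $N\subset\R^n$ be the union of the open balls of radius $\rho$ about $0$ and $o$ and a thin open tube about the segment $[0,o]$. It is axial for the group $O(n-1)$ fixing $e_1$. Write $\hat z=z/|z|$, and let $\sigma$ be the reflection $e_1\mapsto-e_1$. For $\delta\le\rho/4$, remove the open balls of radius $\delta$ about $0$ and $o$, and glue their boundaries by the conformal map
\[
z\longmapsto o+\delta^2\sigma z/|z|^2 .
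\]
The result $N_\delta$ is an axial manifold with a conformal structure. We give it an invariant metric in the conformal class, depending smoothly on $\delta$ and Euclidean outside the balls of radius $2\delta$.

The part of the axis between the balls closes up to a circle $\Gamma\subset N_\delta$. We may perform the equivariant surgery which replaces $\Gamma\times D^{n-1}$ by $D^2\times S^{n-2}$. On the orbit surface, the handle attaches a strip to the boundary and the surgery caps the new boundary circle with a disc. So the result is equivariantly diffeomorphic to $N$, by a diffeomorphism which is the identity outside any given neighborhood of the segment containing the modifications.

On $|z|=\delta$ the differential of the gluing map is the product of the reflections in $e_1$ and $\hat z$. Hence spinors on $N_\delta$ are glued by the rule
\begin{equation}\label{glue}
\psi(o+\sigma z)=\ve\,e_1\hat z\,\psi(z),\qquad|z|=\delta,
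\end{equation}
where the sign $\ve$ depends on the spin structure along $\Gamma$. We fix the sign for which the spin structure extends over the surgery. The flat bundle is trivial on $N$ and on $N_\delta$.

Let $\omega$ be the volume of the unit sphere $S^{n-1}$. Fix a smooth nonincreasing function $\chi_0$ which is $1$ on $[0,1/2]$ and $0$ near $[1,\infty)$, and put
\[
\chi(t)=\chi_0(t/\rho),\qquad w(z)=-\omega^{-1}|z|^{1-n}\chi'(|z|).
\]
The function $w$ is radial and nonnegative, with $\int w=1$ and $\int w^2=C\rho^{-n}$. Consider a Euclidean ball of radius $\rho$ in $\hat M$ with center $p$, together with parallel trivializations of the spinor bundle and of $\cL$. We define $W_p\colon\cB\to H$ by $W_pv=wv$.

A \emph{dumbbell} in $(\hat M,g)$ is an orientation preserving embedding of $N$ which is isometric on the two balls. As $N$ is simply connected, we can lift its coordinate frame to the spin structure and trivialize $\cL$ over it. In these trivializations put
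\begin{equation}\label{theta}
\Theta=-\ve\,\big(W_oe_1W_0^*+W_0e_1^*W_o^*\big).
\end{equation}
Given disjoint dumbbells, indexed by $\alpha$ and all with the same $\rho$, and numbers $\delta_\alpha\le\rho/4$, let $(M_\delta,g_\delta)$ be obtained from $(\hat M,g)$ by attaching the corresponding handles.

\begin{lem}\label{handle}
There is a constant $c_n$ with the following property. Suppose that $K$ is supported outside the dumbbells, that
\[
T=D_g+K+\sum_\alpha\omega\,\delta_\alpha^{n-1}\Theta_\alpha
\]
is invertible, and that $c_n\rho^{-1}\max_\alpha(\delta_\alpha/\rho)^{n+1}\,\|T^{-1}\|<1$. Then $(g_\delta,K)$ is an invertible pair on $M_\delta$.
\end{lem}

\begin{proof}
Let $\psi$ be a zero mode on $M_\delta$. Undo the conformal change in the balls and consider one dumbbell. The functions
\[
\psi^0(z)=\psi(z),\qquad\psi^1(z)=e_1^{-1}\psi(o+\sigma z)
\]
solve the Euclidean Dirac equation on $\delta\le|z|<\rho$. Expand them as $\psi^i=P^i+Q^i$, where $P^i=\sum_{k\ge0}P^i_k$ and $Q^i=\sum_{k\ge0}Q^i_k$, and $P^i_k$, $Q_k^i$ are homogeneous solutions of degrees $k$ and $1-n-k$. On each sphere about the origin the spaces of solutions of different degrees are orthogonal, and multiplication by $\hat z$ interchanges the degrees $k$ and $1-n-k$ \cite{DSS92}. So \eqref{glue} is equivalent to
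\begin{equation}\label{match}
Q^1_k=\ve\,(\delta/|z|)^{n-1+2k}\,\hat zP^0_k,\qquad
Q^0_k=-\ve\,(\delta/|z|)^{n-1+2k}\,\hat zP^1_k .
\end{equation}

Replace $\psi^i$ by $\tilde\psi^i=P^i+(1-\chi)Q^i$, which is smooth on the whole ball. Doing so in every dumbbell, we obtain a spinor $\tilde\psi$ on $\hat M$. It satisfies $(D_g+K)\tilde\psi=0$ outside the balls, while
\[
D\tilde\psi^i=-\chi'\hat zQ^i=\omega|z|^{n-1}w\,\hat zQ^i .
\]
By \eqref{match}, the terms with $k=0$ contribute $\ve\omega\delta^{n-1}wP^1_0$ to $D\tilde\psi^0$ and $-\ve\omega\delta^{n-1}wP^0_0$ to $D\tilde\psi^1$. All terms of the expansions other than $P_0^i$ have mean zero on spheres. Hence $P^0_0=W_0^*\tilde\psi$ and $P^1_0=e_1^*W_o^*\tilde\psi$. Moreover $(D\tilde\psi)(o+\sigma z)=-e_1(D\tilde\psi^1)(z)$. The terms with $k=0$ therefore contribute exactly $-\omega\delta^{n-1}\Theta\tilde\psi$ to $D\tilde\psi$.

It follows that $T\tilde\psi$ consists of the terms with $k\ge1$. They are supported where $\rho/2\le|z|\le\rho$. On a sphere of such a radius, \eqref{match} and orthogonality give
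\[
\Big\|\sum_{k\ge1}Q^i_k\Big\|\le(2\delta/\rho)^{n+1}\|P^{1-i}\|\le(2\delta/\rho)^{n+1}\|\tilde\psi^{1-i}\| .
\]
Since $|\chi'|\le C/\rho$ and all the balls are disjoint,
\[
\|T\tilde\psi\|\le c_n\rho^{-1}\max_\alpha(\delta_\alpha/\rho)^{n+1}\|\tilde\psi\| .
\]
Thus $\tilde\psi=0$. Then all $P^i$ vanish, so all $Q^i$ vanish by \eqref{match}, and $\psi=0$. Lemma~\ref{kernel} finishes the proof.
\end{proof}

\begin{lem}\label{trade}
Let $(g_x,K_x)$, $x\in X$, be a family of invertible pairs with $K_x=0$ for $x$ in a subcomplex $Y$. Then it is homotopic, through families with the same properties, to one in which $K_x=0$ for all $x$.
\end{lem}

\begin{proof}
\emph{Step 1: integral kernels.} Since $\hat M$ is connected, there is an embedded cube $\Omega=[0,1]^n$ which contains any given compact set up to a subset of arbitrarily small volume. So we can make $1_\Omega K_x1_\Omega$ uniformly close to $K_x$. Trivialize the spin structure and $\cL$ over $\Omega$. An odd compact operator supported in $\Omega$ is a norm limit of operators with continuous kernels taking values in $\Cl_n^{\mathrm{odd}}\otimes A$. This space is the closed span of the elements $e_I\otimes\gamma$, where $e_I$ is a monomial of odd length and $\gamma\in\pi$. After a small homotopy we may therefore assume that $K_x=G_x+G_x^*$, where
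\[
\langle\phi',G_x\phi\rangle=\sum_{u\in\mathcal U}\int_\Omega\int_\Omega c_u(x,p,q)\,\phi'(p)^*u\,\phi(q)\,dp\,dq .
\]
Here $\phi,\phi'$ are regarded as spinors for $g_x$, and $\mathcal U$ is a finite set of elements $\pm e_I\otimes\gamma$. The functions $c_u$ are continuous and vanish for $x\in Y$. Since both signs are allowed, we may take $c_u\ge0$.

\emph{Step 2: Riemann sums.} Divide $\Omega$ into $m^n$ equal cubes. For every triple $\alpha=(Q,Q',u)$, consisting of two of these cubes and an element of $\mathcal U$, choose points $p_\alpha,p'_\alpha\in Q$ and $q_\alpha,q_\alpha'\in Q'$. Each cube receives $4|\mathcal U|m^n$ points. So we can arrange that the $g_x$-balls of radius $3\rho$ about all these points are disjoint and lie in $\Omega$, where $\rho=cm^{-2}$ and $c>0$ does not depend on $m$ or $x$.

Using normal coordinates, change $g_x$ inside these balls to a metric $\bar g_x$ which is Euclidean on the concentric balls of radius $2\rho$. The change is $O(\rho)$ in the $C^1$ norm. Define the operators $W_p$ for $\bar g_x$, using the parallel trivializations which agree at $p$ with those of Step~1. Put
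\[
t_\alpha(x)=m^{-2n}c_u(x,p_\alpha,q_\alpha),\qquad
L_x=\sum_\alpha t_\alpha(x)\big(W_{p_\alpha}uW_{q_\alpha}^*+W_{q_\alpha}u^*W_{p_\alpha}^*\big).
\]
Define $L_x'$ by the same formula, with the same numbers $t_\alpha(x)$ but with the operators $W_{p'_\alpha}$ and $W_{q'_\alpha}$. Both sums vanish for $x\in Y$.

We have $0\le t_\alpha\le C_0\rho^n$ for a constant $C_0>0$, and $\|W_p\|^2=C\rho^{-n}$. As the balls are disjoint, $L_x$ and $L_x'$ are bounded independently of $m$. For smooth $\phi$ we have $W_p^*\phi=\phi(p)+o(1)$, uniformly. Hence $\langle\phi',L_x\phi\rangle$ and $\langle\phi',L'_x\phi\rangle$ are, up to $o(1)$, Riemann sums for $\langle\phi',K_x\phi\rangle$. By Lemma~\ref{weak} and \eqref{cont}, there is $C_1$ such that for all large $m$
\begin{equation}\label{bound}
\|(D_g+\tilde K)^{-1}\|\le C_1
\end{equation}
whenever $g$ lies on the segment from $g_x$ to $\bar g_x$ and $\tilde K$ lies in the convex hull of $K_x$, $L_x$ and $L_x'$. In particular our family is homotopic to $(\bar g_x,L_x')$.

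If $\omega\delta^{n-1}\le2C_0\rho^n$, then $\delta/\rho=O(\rho^{1/(n-1)})$ and $\rho^{-1}(\delta/\rho)^{n+1}=O(\rho^{2/(n-1)})$. We now fix $m$ so large that \eqref{bound} holds and that
\begin{equation}\label{small}
\delta\le\rho/4,\qquad 4C_1c_n\rho^{-1}(\delta/\rho)^{n+1}<1\qquad\text{for all such }\delta .
\end{equation}

\emph{Step 3: dumbbells.} For each $\alpha$ we choose a dumbbell $\tau_\alpha$ which takes $0$ to $q_\alpha$ and $o$ to $p_\alpha$, and is isometric within distance $2\rho$ of $0$ and $o$. Its trivializations can be made to agree with those of Step~1 at $q_\alpha$, and to differ from them at $p_\alpha$ by any prescribed $s\otimes\gamma$ with $s\in\Spin(n)$ and $\gamma\in\pi$. Indeed, the homotopy class of the core arc determines $\gamma$. The frame at $p_\alpha$ determines $s$ up to sign, and a full twist of the tube changes that sign. We choose $s$ and $\gamma$ so that $-\ve se_1\otimes\gamma=u$. By \eqref{theta},
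\[
L_x=\sum_\alpha t_\alpha(x)\Theta_\alpha .
\]
Since $n\ge3$, the dumbbells can be taken disjoint from each other and from the primed balls. We make these choices for one metric, and transport them by isotopy extension along straight paths of metrics, so that they depend continuously on $x$.

Correcting the normal derivative of $\tau_\alpha$ by the Gram--Schmidt process, we may assume that $\tau_\alpha^*\bar g_x=\lambda^2g_{\mathrm{eucl}}$ at the points of the segment $[0,o]$. Here $\lambda$ is a function of the first coordinate, equal to $1$ within distance $2\rho$ of the ends. Interpolate between these two metrics at distance about $a$ from the segment. The change is $O(a)$, has bounded gradient, and is supported in a set of volume $O(a^{n-1})$. By \eqref{cont}, for small $a$ we obtain metrics $g^1_x$ such that \eqref{bound} holds, with $2C_1$ in place of $C_1$, along the segment from $\bar g_x$ to $g^1_x$. After the tubes are made thinner, $g^1_x$ is conformally Euclidean on every dumbbell.

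A conformal change which is trivial on all the balls of radius $\rho$ now gives metrics $g^2_x$ for which the dumbbells are isometric embeddings of $N$. Our family is homotopic to $(g^2_x,L_x')$.

\emph{Step 4: the handles.} Apply Lemma~\ref{axial} to the family $(g^2_x,L'_x)$ and the core segments of the dumbbells, and let $r_1$ be the resulting radius. Choose $\delta_0>0$ with $2\delta_0<r_1$, and define $\delta_\alpha(x,t)$, for $0\le t\le1$, by
\[
\omega\,\delta_\alpha(x,t)^{n-1}=t\,t_\alpha(x)+\omega\delta_0^{n-1}.
\]
If $\delta_0$ is small enough, then these numbers satisfy \eqref{small}, and
\[
D_{g^1_x}+(1-t)L'_x+\sum_\alpha\omega\delta_\alpha^{n-1}\Theta_\alpha
=D_{g^1_x}+(1-t)L'_x+tL_x+\omega\delta_0^{n-1}\sum_\alpha\Theta_\alpha
\]
has an inverse of norm at most $4C_1$. By Lemma~\ref{handle}, the pairs $((g^1_x)_\delta,(1-t)L'_x)$ on $M_\delta$ are invertible. By \eqref{conf}, so are the pairs $((g^2_x)_\delta,(1-t)L_x')$.

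\emph{Step 5: cancelling the handles.} Identify the manifolds $N_\delta$, $\delta_0\le\delta\le\rho/4$, with $N_{\delta_0}$ by radial diffeomorphisms supported in the balls. Step~4 then gives a family of invertible pairs over $X\times[0,1]$ with invariant metrics on the copies of $N_{\delta_0}$. Apply Lemma~\ref{axial} to this family and the circles $\Gamma$. Perform the surgery on $\Gamma$ inside an invariant tubular neighborhood which is thin enough for the lemma, and which lies within distance $r_1$ of the segment. Using a partition of unity, extend the metrics invariantly over $D^2\times S^{n-2}$, continuously in $\delta$. The resulting pairs are invertible.

Identify the result of the surgery with $N$, equivariantly and by the identity outside the $r_1$-neighborhood of the segment. Since $N$ is simply connected and the boundary of this neighborhood is connected, the identification extends to the spin structures and flat bundles. We get invariant metrics $k_\delta$ on $N$, Euclidean outside a fixed compact set, such that $k_{\delta_0}$ is Euclidean outside the $r_1$-neighborhood of the segment. Let $g_{x,t}$ be the metric on $\hat M$ which is $k_{\delta_\alpha(x,t)}$ on the dumbbell $\tau_\alpha$ and $g^2_x$ elsewhere. We have shown that
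\[
(g_{x,t},(1-t)L_x'),\qquad0\le t\le1,
\]
is a homotopy of invertible pairs. It ends with a family of invertible metrics.

Finally, all $\delta_\alpha(x,0)$ are equal to $\delta_0$. So the straight path from $g^2_x$ to $g_{x,0}$ consists of metrics which are invariant on the dumbbells and equal to $g^2_x$ outside the $r_1$-neighborhoods of the segments. By the choice of $r_1$, this path joins $(g^2_x,L_x')$ to $(g_{x,0},L_x')$ through invertible pairs. In all the homotopies above the compact operator stays zero over $Y$.
\end{proof}

It remains to relate pairs to $K$-theory. Let $E$ be the free graded $\cB$-module on an even generator $a$ and an odd generator $b$, and let $J$ be the odd involution interchanging them. We also write $J$ for its direct sums.

\begin{lem}\label{ktheory}
\begin{itemize}
\item[(i)] Let $g_x$, $x\in X$, be a family of metrics which is invertible over $Y$ and has index zero in $KO^{-n}(X,Y;A)$. Then the family $(g_x,0)$ over $Y$ extends to a family of invertible pairs over $X$.
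\item[(ii)] Let $g$ be invertible and $k\ge0$. Every element of $KO^{-n}(D^{k+1},S^k;A)$ is the index of a family of pairs which is invertible over $S^k$ and equal to $(g,0)$ at the base point of $S^k$.
\end{itemize}
\end{lem}

\begin{proof}
We first show that $D=D_{g_x}$ nearly contains a summand $(E^l,\xi J)$, for any given $l$ and large $\xi$. Choose a small ball on which the $g_x$-distance $\theta$ from a nearby point is smooth for all $x$, and trivialize the bundles there. Let $f_1,\dots,f_l$ be smooth functions in this ball, with disjoint compact supports and $L^2$ norm $1$. Define an even module map $\iota_0\colon E^l\to H$ by
\[
\iota_0a_i=\sqrt2\,f_i\cos(\xi\theta)\,1,\qquad\iota_0b_i=-\sqrt2\,f_i\sin(\xi\theta)\,d\theta\cdot1 .
\]
Since $|d\theta|=1$, the operator $D\iota_0-\xi\iota_0J$ stays bounded as $\xi\to\infty$. Integration by parts gives $\iota_0^*\iota_0=1+O(1/\xi)$, and $\iota_0^*\phi\to0$ for every $\phi\in H$. So $\iota=\iota_0(\iota_0^*\iota_0)^{-1/2}$ is an isometry, $R=D\iota-\xi\iota J$ is bounded, and $\iota^*\phi\to0$, all uniformly in $x$. The operator $\iota^*R$ is self-adjoint. Put
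\[
D_\xi=D-R\iota^*-\iota R^*+\iota R^*\iota\iota^* .
\]
This is an odd self-adjoint compact perturbation of $D$, and $D_\xi\iota=\xi\iota J$. Hence $D_\xi=D^\perp\oplus\xi J$ on $H=H^\perp\oplus\iota E^l$. The differences $D_\xi-D$ satisfy the hypotheses of Lemma~\ref{weak}. Therefore, for large $\xi$, over any compact set of parameters where $D$ is invertible the straight paths
\begin{equation}\label{path}
D^\perp\oplus J\ \leadsto\ D^\perp\oplus\xi J\ \leadsto\ D
\end{equation}
consist of invertible compact perturbations of $D$.

(i) For small $\nu>0$ put $\Lambda=\max(|D|,\nu)^{1/2}$ and $F=D\Lambda^{-2}$. Then $F^2-1$ is compact and vanishes over $Y$. The index is the class of $(C_0(X\setminus Y;H),F)$ in $KK(\R,C_0(X\setminus Y;\cB))$. As it is zero, this cycle becomes operator homotopic to a degenerate one after a degenerate cycle is added \cite{Kas80}. A degenerate cycle is determined by the $+1$ eigenspace of its operator. So, by the stabilization theorem, we may take the added cycle to be the sum of countably many copies of $(C_0(X\setminus Y;E),J)$.

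Modulo compact operators, the homotopy is a path of odd self-adjoint unitaries. Such a path is given by conjugation with a path of even unitaries starting at $1$, and the latter lifts. Hence $F\oplus J+K'$ is an involution for some odd self-adjoint compact family $K'$ vanishing over $Y$. Let $\beta$ be the direct sum of a compactly supported function of $D$, equal to $1$ on a long interval, and the projection onto $E^l$ with $l$ large. Then $\beta K'\beta$ is close to $K'$, so $F\oplus J+\beta K'\beta$ is invertible on $H\oplus E^l$. Multiplying on both sides by $\Lambda\oplus1$, we find that
\[
D\oplus J+K''
\]
is invertible on $H\oplus E^l$, where $K''=(\Lambda\oplus1)\beta K'\beta(\Lambda\oplus1)$ is compact and vanishes over $Y$.

Let $\Pi$ be the projection of $H\oplus E^l$ onto $H^\perp\oplus E^l$. As $\xi\to\infty$ we have $\Pi K''\Pi\to K''$ in norm. By Lemma~\ref{weak}, $D_\xi\oplus J+\Pi K''\Pi$ is invertible for large $\xi$. Hence so is its direct summand $D^\perp\oplus J+\Pi K''\Pi$ on $H^\perp\oplus E^l$. We identify this module with $H$ by means of $\iota$, and obtain an invertible compact perturbation of $D$ for every $x$. Over $Y$ it equals $D^\perp\oplus J$. The path \eqref{path} and the homotopy extension property now give (i).

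(ii) By the description of graded $K$-theory in terms of odd self-adjoint unitaries \cite{vD88,Roe04}, every element is represented by a family $T_x$ of odd self-adjoint endomorphisms of some $E^l$, invertible over $S^k$ and equal to $J$ at the base point. For large $\xi$ the operator $D^\perp$ associated with $g$ is invertible. So $D^\perp\oplus T_x$ is a family of compact perturbations of $D_g$ with the required index. At the base point we deform it to $D_g$ along \eqref{path}. This homotopy extends over $S^k$ through invertible pairs, and then over $D^{k+1}$ because the space of all pairs is convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $g_x$, $x\in X$, be a family of metrics, invertible over $Y$, with index zero. By Lemma~\ref{ktheory}(i), its restriction to $Y$ extends to a family of invertible pairs over $X$. Lemma~\ref{trade} deforms this to a family of invertible metrics, and over $Y$ the deformation stays within invertible metrics. By homotopy extension we obtain the following statement.
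\begin{itemize}
\item[($*$)] If the index vanishes in $KO^{-n}(X,Y;A)$, then $g|_Y$ extends to a family of invertible metrics over $X$.
\end{itemize}
Taking $X$ to be a point and $Y$ empty shows that $\cR^A(M)_h$ is nonempty if $\ind(M,h)=0$. The converse is clear.

Now let $g$ be any invertible metric and $k\ge0$. The index difference induces the map
\[
\pi_k(\cR^A(M)_h,g)\longrightarrow KO^{-n}(D^{k+1},S^k;A)=KO_{n+k+1}(A)
\]
which assigns to a sphere of invertible metrics the index of a disc of metrics filling it. By ($*$), only the trivial class is sent to zero. As $g$ is arbitrary, the map is injective, for $k=0$ as well.

Given an element of $KO_{n+k+1}(A)$, represent it as in Lemma~\ref{ktheory}(ii). Apply Lemma~\ref{trade} with $X=S^k$ and $Y$ the base point, and extend the homotopy over $D^{k+1}$ by convexity. The index does not change. We arrive at a sphere of invertible metrics with the given index, whose base point is joined to $g$ by a path of invertible metrics. So the map is surjective.
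\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
The regular representation $\cV=\ell^2\pi$ of $A=C^*_r\pi$ is faithful, and $H\otimes_A\cV$ is the space of $L^2$ spinors on $\widetilde M$. So $g$ is invertible if and only if zero is not in the spectrum of the Dirac operator of $\widetilde M$. The index $\ind(M)$ is the Rosenberg index. Both statements now follow from Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bundle}]
The condition is clearly necessary. For the converse we take $A=\R$ and argue by induction over the skeleta $X_k$, starting with $X_{-1}=\emptyset$. Suppose that we have a fiberwise metric which is invertible over $X_{k-1}$ and has index zero in $KO^{-n}(X,X_{k-1})$. Over each $k$-cell the bundle is trivial and the relative index vanishes. By ($*$), we can make the metric invertible over $X_k$ without changing it over $X_{k-1}$.

Its index in $KO^{-n}(X,X_k)$ maps to zero in $KO^{-n}(X,X_{k-1})$. Hence it is the coboundary of an element of
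\[
KO^{-n-1}(X_k,X_{k-1})=\bigoplus_{k\text{-cells}}KO_{n+k+1}(\R).
\]
If we alter the metrics over the $k$-cells, keeping them invertible, the index changes by the coboundary of the corresponding index differences. By Theorem~\ref{main}, these take all possible values. So we can make the index vanish in $KO^{-n}(X,X_k)$, and the induction continues.
\end{proof}

\end{document}
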